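\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\fin}{\hfill$\square$\medskip}

\title{Spinors and the Rigidity of Embedded\\ Constant Mean Curvature Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent If a constant mean curvature surface of $\R^3$ has a second isometric immersion with the same mean curvature, the spinorial form of Lawson's correspondence yields a solution of the Dirac equation with a bounded primitive. We prove a Liouville theorem for such solutions on properly embedded surfaces, with no assumption on curvature, area growth or topology. We deduce that every connected properly embedded surface of nonzero constant mean curvature is rigid, and that its intrinsic isometries extend to $\R^3$. This settles the rigidity conjecture of Meeks and Tinaglia for all properly embedded surfaces which are not minimal.
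\end{abstract}

\section{Introduction}

By a theorem of Friedrich \cite{Fr}, the isometric immersions into $\R^3$ of a simply connected surface with mean curvature $H$ correspond to the unit solutions of the Dirac equation
\begin{equation}\label{dirac}
D\psi=H\psi .
\end{equation}
Nakad and Roth \cite{NR} obtained a similar description in the homogeneous spaces $\mathbb{E}(\kappa,\tau)$ by restricting $\mathrm{Spin^c}$ Killing spinors. They used it to reduce the correspondences of Lawson \cite{La} and Daniel \cite{Da} to an algebraic operation: one changes the relative phase of the two half-spinors.

When $H$ is constant, a simply connected surface which is not umbilical has a circle of non-congruent isometric immersions with mean curvature $H$. In general these associate immersions have periods, and the surface is called rigid if none of them, apart from the given one, is single valued. Meeks and Tinaglia \cite{MT} conjectured that
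\begin{center}
{\it a complete embedded constant mean curvature surface of $\R^3$\\ is rigid, unless it is a helicoid.}
\end{center}
For minimal surfaces, Choi, Meeks and White \cite{CMW} had proved this for properly embedded surfaces with more than one end. For $H\neq0$, it is proved in \cite{MT} when the curvature is bounded and the genus is finite, and also for bounded curvature under growth conditions on the area or the genus. These hypotheses exclude the triply periodic surfaces, as well as all surfaces of unbounded curvature. Smyth and Tinaglia \cite{ST} showed that a nonzero force or torque leaves only finitely many single valued associates; see \cite{MF,VF} for recent work on immersions whose force and torque vanish. The analogous uniqueness statement fails for immersed tori of non-constant mean curvature \cite{BHS}.

In this paper, we prove the conjecture for every properly embedded surface with $H\neq0$ (see Theorem \ref{main}). The phase change of \cite{NR} turns a single valued associate into a solution of \eqref{dirac} having a \emph{bounded} primitive, namely Lawson's cousin in a $3$-sphere. We extend this primitive harmonically to the mean convex side $\Omega$ of the surface and show that the solution is constant (see Theorem \ref{liouville}). Extending spinors to the enclosed domain is the method of Hijazi, Montiel and Zhang \cite{HMZ}, which follows Reilly \cite{Re}. For compact mean convex surfaces, uniqueness results were obtained in this way by Hijazi and Montiel \cite{HM} and, with harmonic extensions, by Miao and Wang \cite{MW}. The new point is a localized identity whose error term is quadratic in the twistor operator and contains no integral over the surface. This is why no bound on the area is needed.

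A second difficulty is that the two immersions may induce different spin structures. The spinor is then defined only up to sign, and this sign has to be extended to $\Omega$. We do so with stable free boundary surfaces, using the argument of Schoen and Yau \cite{SY} in the form given in \cite{CFP,Am}. The resulting inequality is sharp on the cylinder, and the limiting case is treated by a concentration argument in the manner of Brezis and Merle \cite{BM}.

\section{Preliminaries}

This section fixes the notation for spinors on surfaces of $\R^3$ (see \cite{Fr,KPP,NR}) and collects what we need about associate surfaces and mean convex domains.

\subsection{Surfaces and induced spinors}

{\bf Spinors on $\R^3$:} We identify $\R^3$ with the imaginary quaternions, so that $XZ=-\la X,Z\ra+X\times Z$. A spinor field is an $\HH$-valued function, Clifford multiplication is the left product, and parallel spinors are constants. For the real scalar product of $\HH$,
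$$\la X\psi,\psi'\ra=-\la\psi,X\psi'\ra,\qquad \la X\psi,Z\psi\ra=\la X,Z\ra|\psi|^2 .$$

\noindent{\bf The Gauss formula:} Let $M$ be a surface with unit normal $\nu$, shape operator $A=-d\nu$ and mean curvature $H=\frac12\mathrm{tr}A$. For tangent vectors we put $JX=\nu\times X=\nu X$, and $\{t_1,t_2=Jt_1\}$ denotes a local orthonormal frame. The Clifford multiplication and the spin connection of $M$ are given by
$$X\bullet\psi=X\nu\psi,\qquad \partial_X\psi=\nabla_X\psi+\tfrac12AX\bullet\psi .$$
Hence \eqref{dirac} is equivalent to
\begin{equation}\label{tang}
t_1\partial_{t_1}\psi+t_2\partial_{t_2}\psi=0 .
\end{equation}
Multiplying by $\nu$, we see that \eqref{tang} says that the $1$-form $X\mapsto X\psi$ is closed. We call $\varphi$ a \emph{primitive} of $\psi$ if $d\varphi(X)=X\psi$ for all tangent vectors $X$. In this case \eqref{tang} holds, and
\begin{equation}\label{lap}
\Delta_M\varphi=2H\nu\psi .
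\end{equation}

\noindent{\bf Twisted spinors:} A character $\varepsilon:H_1(M;\Z)\to\{\pm1\}$ defines a flat real line bundle $L$. An $L$-valued spinor is locally an $\HH$-valued function, which is multiplied by $\varepsilon(\gamma)$ after continuation along a loop $\gamma$. The local formulas are unchanged, and the scalar product of two $L$-valued spinors is a function.

\subsection{Basic facts about associate surfaces}

\begin{defn}[{\bf Rigidity}]
A connected surface $M\subset\R^3$ of constant mean curvature $H$ is \emph{rigid} if every isometric immersion $F:M\to\R^3$ with constant mean curvature $\pm H$ is the restriction of an isometry of $\R^3$.
\end{defn}

Assume that $H=1$ and that $F$ violates this condition. We choose the normal $\nu'$ of $F$ for which its mean curvature is $1$. Replacing $F$ by $-F$ if necessary, the frame $\{dF(t_1),dF(t_2),\nu'\}$ is direct. Write $A=\mathrm{Id}+A_0$, and let $A'$ be the shape operator of $F$. The two Hopf differentials are holomorphic by the Codazzi equation and have the same modulus by the Gauss equation. Since $A'\not\equiv A$, we get
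$$A'=\mathrm{Id}+e^{\theta J}A_0,\qquad 0<\theta<2\pi,\qquad A_0\not\equiv0 .$$
We put $s=\sin\frac\theta2\in(0,1]$. There is a unit quaternion $q$, defined up to sign at each point, such that
\begin{equation}\label{defq}
dF(X)=\overline q\,X\,q,\qquad \nu'=\overline q\,\nu\,q .
\end{equation}
Thus $q$ is an $L$-valued spinor for some character $\varepsilon$.

\begin{lem}\label{lawson}
The spinor $q$ is not locally constant. The unit $L$-valued spinor $Y=(\cos\frac\theta2-s\nu)\,q$ satisfies
\begin{equation}\label{dY}
dY(X)=s\,Xq .
\end{equation}
In particular, $Y/s$ is a bounded primitive of $q$, and every closed curve $\gamma\subset M$ with $\varepsilon(\gamma)=-1$ has length at least $\pi/s$.
\end{lem}
\pf Let $\omega=dq\,\overline q$. Differentiating $dF(Z)=\overline qZq$ along $X$, for a tangent field $Z$, gives $2Z\times\omega(X)=\la(A'-A)X,Z\ra\nu$. Therefore
$$\omega(X)=\tfrac12J(e^{\theta J}-\mathrm{Id})A_0X=-s\,e^{\theta J/2}A_0X,$$
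which is not identically zero. Left multiplication by $\cos\frac\theta2-s\nu$ acts on tangent vectors as $e^{-\theta J/2}$, so $dY(X)=(sAX-sA_0X)q=sXq$. Finally, if $\varepsilon(\gamma)=-1$, then $Y$ travels along $\gamma$ with speed $s$ between two antipodal points of $\Ss^3$.\fin

\begin{rem}
Left multiplication by $\nu$ is the action of $t_1\bullet t_2$. Hence $Y$ is obtained from $q$ by multiplying its two half-spinors by opposite phases. This is the operation used in \cite{NR}, and $Y/s$ is a Lawson cousin of $M$ in the sphere of radius $1/s$.
\end{rem}

\subsection{Basic facts about the mean convex side}

Let $M\subset\R^3$ be connected and properly embedded, with $H\geq1$. It separates $\R^3$ into two domains. We denote by $\Omega$ the one into which $\nu$ points, by $d$ the distance to $M$ in $\Omega$, and by $B_r$ the ball of radius $r$ centered at the origin.

\begin{lem}\label{hardy}
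We have $d\leq1$. For every $\delta>0$ and every Lipschitz function $u$ with compact support in $\Ob$,
$$\int_{\Omega\cap\{d<\delta\}}u^2\leq2\delta\int_Mu^2+4\delta^2\int_\Omega|\nabla u|^2 .$$
\end{lem}
\pf At a point of $M$ nearest to $x\in\Omega$, the principal curvatures $\kappa_j$ are at most $1/d(x)$, so $d\leq1$. Outside the cut locus, $\Delta d=-\sum_j\kappa_j/(1-d\kappa_j)\leq0$. Since $d$ is locally semiconcave, $\Delta d\leq0$ as a distribution. Thus $\int_\Omega\la\nabla g,\nabla d\ra\geq-\int_Mg$ for compactly supported Lipschitz functions $g\geq0$. With $g=u^2(\delta-d)_+$, we obtain
$$\int_{\{d<\delta\}}u^2\leq\delta\int_Mu^2+2\delta\int_{\{d<\delta\}}|u||\nabla u|,$$
and Young's inequality concludes the proof.\fin

\section{A Liouville theorem via spinors}

In this section, $M$ is connected and properly embedded, and $H\geq1$ is not assumed to be constant. We fix a flat real line bundle $L$ on $\Ob$ and a smooth $L$-valued spinor $\psi$ on $M$ having a bounded primitive $\varphi$.

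\subsection{The harmonic extension and its twistor operator}

There is a bounded harmonic $L$-valued spinor $\Phi$ on $\Omega$, smooth up to $M$, with $\Phi=\varphi$ on $M$. Indeed, solve the Dirichlet problem on $\Omega\cap B_r$ with data $\varphi$ cut off near $\partial B_r$. The norm of the solution is subharmonic, hence at most $\sup|\varphi|$. Local Schauder estimates then allow us to let $r\to\infty$. The interior gradient estimate gives
\begin{equation}\label{grad}
|\nabla\Phi|\leq C\,\sup|\varphi|\,/\,d .
\end{equation}
Let $\{e_1,e_2,e_3\}$ be the standard basis and $\epsilon_{kij}$ the alternating symbol. Repeated indices are summed. We define
$$\Psi=-\tfrac13\,e_j\partial_j\Phi,\qquad P_j=\partial_j\Phi-e_j\Psi\quad\text{on }\Ob,\qquad\quad \zeta=\partial_\nu\Phi-\nu\psi\quad\text{on }M .$$
The $1$-form $P$ is the twistor operator applied to $\Phi$.

\begin{lem}\label{algebra}
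On $\Omega$, we have
\begin{equation}\label{bulk}
|\nabla\Phi|^2=|P|^2+3|\Psi|^2,\quad |\nabla^2\Phi|^2=|\nabla P|^2+3|\nabla\Psi|^2,\quad \partial_k\Psi=-\epsilon_{kij}\partial_iP_j .
\end{equation}
On $M$, for every tangent vector $X$, we have
\begin{equation}\label{bdry}
\Psi=\psi-\tfrac13\nu\zeta,\qquad P(X)=\tfrac13X\nu\zeta,\qquad |P|^2=\tfrac23|\zeta|^2,
\end{equation}
\begin{equation}\label{normal}
\tfrac12\partial_\nu|\nabla\Phi|^2=2H|\zeta|^2+\mathrm{div}_MV,\qquad\text{where }V(X)=\la\zeta,X\psi\ra .
\end{equation}
\end{lem}
\pf We have $e_jP_j=0$, which gives the first two identities of \eqref{bulk}. Moreover $e_i\partial_i\Psi=\frac13\Delta\Phi=0$ and $\epsilon_{kij}e_j=e_ke_i+\delta_{ki}$. Hence
$$\epsilon_{kij}\partial_iP_j=-\epsilon_{kij}e_j\partial_i\Psi=-\partial_k\Psi .$$
On $M$, we have $\partial_X\Phi=X\psi$ and $\partial_\nu\Phi=\nu\psi+\zeta$, so $e_j\partial_j\Phi=-3\psi+\nu\zeta$. This gives the values of $\Psi$ and $P(X)$, and also $P(\nu)=\frac23\zeta$. Thus \eqref{bdry} holds.

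Since $\Phi$ is harmonic, \eqref{lap} yields
$$\nabla^2\Phi(\nu,\nu)=2H\partial_\nu\Phi-\Delta_M\varphi=2H\zeta .$$
We also have
$$\nabla^2\Phi(X,\nu)=\partial_X(\nu\psi+\zeta)+(AX)\psi=\nu\partial_X\psi+\partial_X\zeta .$$
Consequently,
$$\tfrac12\partial_\nu|\nabla\Phi|^2=2H\la\zeta,\nu\psi+\zeta\ra+\la\nu\partial_{t_j}\psi,t_j\psi\ra+\la\partial_{t_j}\zeta,t_j\psi\ra .$$
The second term equals $\la\nu t_j\partial_{t_j}\psi,\psi\ra$, which vanishes by \eqref{tang}. The third equals $\mathrm{div}_MV-2H\la\zeta,\nu\psi\ra$ by \eqref{lap}. This proves \eqref{normal}.\fin

\begin{prop}\label{identity}
For every $w\in C_c^\infty(\R^3)$,
\begin{equation}\label{reilly}
\int_\Omega w|\nabla^2\Phi|^2+2\int_MHw|\zeta|^2=-\int_\Omega\partial_kw\,\Big(\la\partial_kP_j,P_j\ra+3\epsilon_{kij}\la P_j,\partial_i\Psi\ra\Big).
\end{equation}
\end{prop}
\pf Let $Z$ be the part of $\nabla w$ tangent to $M$. We multiply $\frac12\Delta|\nabla\Phi|^2=|\nabla^2\Phi|^2$ by $w$ and integrate, the outer normal being $-\nu$. By \eqref{normal} and \eqref{bulk}, the left side of \eqref{reilly} equals
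\begin{equation}\label{step}
-\int_\Omega\partial_kw\,\la\partial_kP_j,P_j\ra-3\int_\Omega\partial_kw\,\la\partial_k\Psi,\Psi\ra+\int_M\la\zeta,Z\psi\ra .
\end{equation}
In the middle term, we substitute $\partial_k\Psi=-\epsilon_{kij}\partial_iP_j$ and integrate by parts. The Hessian of $w$ drops out by symmetry, and we get
$$-3\int_\Omega\epsilon_{kij}\,\partial_kw\,\la P_j,\partial_i\Psi\ra-3\int_M\la P(Z\times\nu),\Psi\ra .$$
Since $Z\times\nu=Z\nu$, \eqref{bdry} gives $P(Z\times\nu)=-\frac13Z\zeta$. The boundary integrand is therefore
$$\la Z\zeta,\psi-\tfrac13\nu\zeta\ra=-\la\zeta,Z\psi\ra ,$$
which cancels the last term of \eqref{step}.\fin

\subsection{Spinors with a bounded primitive}

We can now prove the result of this section.

\begin{thm}\label{liouville}
Let $M\subset\R^3$ be a connected properly embedded surface with $H\geq1$, and $L$ a flat real line bundle on its closed mean convex side $\Ob$. Every $L$-valued spinor $\psi$ on $M$ having a bounded primitive is locally constant.
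\end{thm}
\pf Take $w=\eta^2$ in \eqref{reilly}. By \eqref{bulk}, the right side is at most $C\int_\Omega|\eta||\nabla\eta||P||\nabla^2\Phi|$. Young's inequality and Lemma \ref{algebra} give
$$\int_\Omega\eta^2|\nabla P|^2+\int_M\eta^2|P|^2\leq C\int_\Omega|\nabla\eta|^2|P|^2 .$$
We apply Lemma \ref{hardy} to $u=\eta|P|$. We obtain a constant $C_0\geq1$ such that
\begin{equation}\label{cacc}
\int_{\Omega\cap\{d<\delta\}}\eta^2|P|^2\leq C_0\,\delta\int_\Omega|\nabla\eta|^2|P|^2,\qquad 0<\delta\leq2 .
\end{equation}
By approximation, this holds for Lipschitz $\eta$ with compact support. Put $I(r)=\int_{\Omega\cap B_r}|P|^2$, which is finite because $M$ is proper.

We first show that $I$ grows at most cubically. Let $0<t\leq1$, and let $\eta$ decrease linearly from $1$ on $B_r$ to $0$ outside $B_{r+t}$. We use \eqref{cacc} where $d<\delta$, and \eqref{grad} together with $|P|\leq|\nabla\Phi|$ where $d\geq\delta$. With $\delta=t^2/(32C_0)$, this gives
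$$I(r)\leq\tfrac1{32}\,I(r+t)+C\,t^{-4}r^3 .$$
Iterating along the radii $r+1-2^{-j}$, $j\geq0$, we get for every $n$
$$I(r)\leq32^{-n}I(r+1)+C(r+1)^3\sum_{j\geq0}32^{-j}16^{\,j+1}.$$
Letting $n\to\infty$, we find $I(r)\leq C(r+1)^3$.

Now take $\delta=2$ in \eqref{cacc}, so that the left side is an integral over all of $\Omega$. A cutoff between $B_r$ and $B_{2r}$ gives $I(r)\leq2C_0r^{-2}I(2r)$. Using this twice, for $r\geq1$,
$$I(r)\leq Cr^{-4}I(4r)\leq C/r .$$
Since $I$ is nondecreasing, $P=0$. By Lemma \ref{algebra}, $\Psi$ is locally constant, $\zeta=0$, and $\psi=\Psi$ on $M$.\fin

\section{Rigidity of embedded surfaces via spinors}

From now on, $M$ is connected and properly embedded with $H=1$. In order to apply Theorem \ref{liouville} to the spinor $q$ of Lemma \ref{lawson}, we have to show that its character is trivial on the cycles which bound in $\Ob$.

For an oriented surface $S$ with boundary, we denote by $N$ its unit normal, by $A_S$ its second fundamental form, with trace-free part $A_S^0$, and by $H_S$ its mean curvature. The boundary has arc length $\sigma$ and geodesic curvature $k$ in $S$.

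\subsection{Stable surfaces in the mean convex side}

\begin{prop}\label{stable}
Let $\varepsilon$ be a character of $H_1(M;\Z)$ which equals $-1$ on some cycle bounding in $\Ob$. Then there are numbers $\beta_n\to0$ and smooth compact connected oriented surfaces $S_n\subset\Ob$ of bounded area with the following properties.
\begin{enumerate}
\item $S_n$ meets $M$ orthogonally along $\partial S_n$, and $\varepsilon=-1$ on some component of $\partial S_n$.
\item $\int_{S_n}H_{S_n}^2\leq4\beta_n$.
\item For every smooth function $f$ on $S_n$,
\begin{multline}\label{stab}
\int_{S_n}|A^0_{S_n}|^2f^2\leq\|\nabla f\|_2^2+\int_{\partial S_n}(k-2)f^2\\
+8\beta_n\|f\|_\infty^2+4\sqrt{\beta_n}\,\|f\|_\infty\|\nabla f\|_2 .
\end{multline}
\end{enumerate}
\end{prop}
\pf Fix an integral $2$-chain $S_0$ in $\Ob$ with $\partial S_0\subset M$ and $\varepsilon(\partial S_0)=-1$. Choose $R$ large, with $S_0\subset B_{R/2}$ and $\partial B_R$ transverse to $M$. We endow $B_R$ with the hyperbolic metric $\rho^2|dx|^2$, where $\rho=(1-|x|^2/R^2)^{-1}$. Its curvature is $-4/R^2$.

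For $R'<R$ close to $R$, we minimize the hyperbolic area outside $M$ among the integral currents in $\Ob\cap\overline B_{R'}$ which are homologous to $S_0$ relative to $M$. A minimizer exists by the compactness theorem \cite{Fe}, and its hyperbolic area is at most twice the Euclidean area $|S_0|$.

We claim that it avoids $\partial B_{R'}$ if $R'$ is close enough to $R$. By transversality, in hyperbolic balls of a fixed radius, $\Ob\cap\overline B_{R'}$ is bi-Lipschitz to a piece of $\R^3$, of a half-space or of a quarter-space, with constants independent of $R'$. The usual comparison argument with the relative isoperimetric inequality then gives a lower density bound for the minimizer which is independent of $R'$. So its support has finitely many components, whose hyperbolic diameters are bounded independently of $R'$. A component meeting $\partial B_{R'}$ would thus have Euclidean diameter $O(R-R')$. It would lie in a small half-ball or quarter-ball of $\Ob\cap\overline B_{R'}$, where every cycle relative to $M$ bounds. Removing it would decrease the area, and this proves the claim.

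In dimension three, such a relative area minimizer is regular in the interior \cite{Fe} and at the free boundary \cite{Gr,DM}. It is an integer combination of smooth compact embedded oriented surfaces, which meet $M$ orthogonally along their boundaries and are minimal and stable for the hyperbolic metric. Its boundary is homologous to $\partial S_0$ in $M$. Hence one connected component $S$ has a boundary curve on which $\varepsilon=-1$. The Euclidean area of $S$ is at most $2|S_0|$, and
$$\beta:=R^{-2}\int_S\rho^2\leq2|S_0|R^{-2}.$$

From here on, all quantities are Euclidean. The mean curvature vector of $S$, of length $|H_S|$, is $(\nabla\log\rho)^\perp$, and $|\nabla\log\rho|\leq2\rho/R$. This gives the second property. As $\log\rho$ is convex, we also get $\Delta_S\log\rho\geq0$.

Along $\partial S$, the outer conormal is $-\nu$ and $N$ is tangent to $M$. The normal curvature of $\partial S$ in $M$ is $k$, so $\la AN,N\ra=2-k$. The hyperbolic Ricci curvature is $-8/R^2$. Rewriting the free boundary stability inequality by the formulas of conformal change, we obtain
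$$0\leq\int_S\Big(|\nabla f|^2-|A_S^0|^2f^2+\frac{8\rho^2}{R^2}f^2\Big)+\int_{\partial S}\big(k-2+\partial_\nu\log\rho\big)f^2 .$$
By the divergence theorem on $S$,
$$\int_{\partial S}f^2\partial_\nu\log\rho=-\int_S\big(f^2\Delta_S\log\rho+2f\la\nabla f,\nabla\log\rho\ra\big)\leq4\sqrt\beta\,\|f\|_\infty\|\nabla f\|_2 .$$
This is \eqref{stab}. It remains to take a sequence $R\to\infty$.\fin

\subsection{The limiting case}

The next statement shows that discs which are almost extremal in \eqref{stab} are almost round. It does not involve $M$, whose curvature may be unbounded near these discs.

\begin{prop}\label{round}
Let $S_n\subset\R^3$ be smooth compact oriented discs of bounded area, with boundary curves $\gamma_n$ of length $\ell_n\to\pi$, and with $\int_{S_n}|A_{S_n}|^2\to0$. Assume that there are $\delta_n\to0$ such that, for every smooth function $\xi$ on $S_n$,
\begin{equation}\label{almost}
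\Big|\int_{\partial S_n}(k-2)\,\xi\Big|\leq\delta_n\big(\|\xi\|_\infty+\|\nabla\xi\|_2\big).
\end{equation}
Then there are orthogonal unit vectors $a$ and $b$ such that, along a subsequence and for suitable origins of the arc length,
$$\int_0^{\ell_n}\Big(|N-a|+|\gamma_n'(\sigma)-e^{\sigma a}\,b\,e^{-\sigma a}|\Big)\,d\sigma\longrightarrow0 .$$
\end{prop}
\pf We pass to subsequences without further mention.

\medskip\noindent{\it Step 1: Normalization.} Divide $\partial S_n$ into eight arcs of equal length by consecutive points $p_0,\dots,p_7$. The extremal distances between the two pairs of opposite sides of the quadrilateral $p_0p_2p_4p_6$ are reciprocal. Shifting the labels by two if necessary, we may assume that the extremal distance between $[p_2,p_4]$ and $[p_6,p_0]$ is at most $1$.

Let $G_n:\overline\DD\to S_n$ be the orientation preserving conformal parametrization sending three fixed points $z_0,z_1,z_2\in\partial\DD$ to $p_0,p_1,p_2$. Let $e^{2u_n}|dz|^2$ be the induced metric and $h_n$ the harmonic function equal to $u_n$ on $\partial\DD$. We use polar coordinates $z=re^{i\alpha}$. The measures $m_n=\frac{2\pi}{\ell_n}e^{h_n}d\alpha$ on $\partial\DD$ converge weakly to a measure $m$ of mass $2\pi$. By Jensen's inequality, $c_n=e^{h_n(0)}\leq\ell_n/2\pi$, so we may assume that $c_n\to c\geq0$.

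\medskip\noindent{\it Step 2: A representation of $h_n$.} For a measure $\mu$ on $\partial\DD$, put
$$U[\mu](z)=-\frac1\pi\int\log|z-z'|\,d\mu(z').$$
This function is harmonic in $\DD$ and vanishes at $0$. Its normal derivative is $\mu$ minus its mean value. If $\mu\geq0$ has mass $\lambda$ and $p\lambda<\pi$, Jensen's inequality gives
\begin{equation}\label{jensen}
\int_{\partial\DD}e^{pU[\mu]}\,d\alpha\leq\int_{\partial\DD}|z-1|^{-p\lambda/\pi}\,d\alpha<\infty .
\end{equation}
We have $k\,d\sigma=(1+\partial_ru_n)d\alpha$. The Gauss equation gives $\|\Delta u_n\|_{L^1(\DD)}\to0$, and for harmonic $\xi$ we have $\int_{\partial\DD}\xi\,\partial_r(u_n-h_n)=\int_\DD\xi\Delta u_n$. By \eqref{almost}, the measure $(1+\partial_rh_n)d\alpha-m_n$ is therefore bounded by $o(1)(\|\xi\|_\infty+\|\nabla\xi\|_2)$ on harmonic functions $\xi$. The Hahn--Banach theorem gives
$$(1+\partial_rh_n)\,d\alpha=m_n+\mu_n+\partial_rg_n\,d\alpha ,$$
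where the total variation of the measure $\mu_n$ tends to $0$, and $g_n$ is harmonic with $g_n(0)=0$ and $\|\nabla g_n\|_2\to0$. Hence
\begin{equation}\label{rep}
e^{h_n}=c_n\,e^{U[m_n]+V_n},\qquad V_n=U[\mu_n]+g_n .
\end{equation}
In $L^1(\partial\DD)$, we have $V_n\to0$ and $U[m_n]\to U[m]$. Moreover, for each $p<\infty$, $e^{|V_n|}$ is bounded in $L^p(\partial\DD)$ for large $n$. This follows from \eqref{jensen} and the Moser--Trudinger trace inequality $\int_{\partial\DD}e^{g}\leq2\pi\exp(\frac1{4\pi}\|\nabla g\|_2^2)$, valid for harmonic $g$ with $g(0)=0$.

\medskip\noindent{\it Step 3: The measure $m$ has no atoms.} Suppose that $m(\{z\})<\pi$. Apply \eqref{jensen} to the restriction of $m_n$ to a small arc around $z$. By \eqref{rep}, $e^{h_n}/c_n$ is bounded in $L^p$ near $z$ for some $p>1$. So $m$ is absolutely continuous near $z$, and vanishes near $z$ if $c=0$. In particular, every atom has mass at least $\pi$.

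Assume that there is an atom $z'$. Then $e^{U[m](z)}\geq C^{-1}|z-z'|^{-1}$ is not integrable, and Fatou's lemma forces $c=0$. Thus $m$ is a sum of at most two atoms, each of mass at least $\pi$. The open arc from $z_0$ to $z_2$ through $z_1$ has mass at most $\pi/2$, so it contains no atom. The closed arcs $[z_0,z_1]$ and $[z_1,z_2]$ have mass at least $\pi/4$. Hence the atoms are $z_0$ and $z_2$, and each has mass $\pi$.

In a small neighborhood of $z_2$, the $m_n$-mass preceding $z_2$ is at most $\pi/4$, so the mass following $z_2$ is at least $3\pi/4-o(1)$. It follows that $G_n^{-1}([p_2,p_4])$ shrinks to $z_2$. In the same way, $G_n^{-1}([p_6,p_0])$ shrinks to $z_0$. Their extremal distance tends to infinity, which contradicts Step 1.

\medskip\noindent{\it Step 4: The limit is a round disc.} Since $m$ has no atoms, \eqref{jensen} and \eqref{rep} show that $e^{h_n}/c_n$ is bounded in $L^2(\partial\DD)$. Thus $c>0$. With $h=\log c+U[m]$, we get $e^{h_n}\to e^h$ in $L^1(\partial\DD)$, hence $m=2e^hd\alpha$ and $1+\partial_rh=2e^h$.

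Let $h^*$ be a harmonic conjugate of $h$ and $W$ a holomorphic primitive of $e^{h+ih^*}$. The function $W'$ belongs to the Hardy space $H^2$. The curve $W(e^{i\alpha})$ has speed $e^h$, and its tangent angle $\alpha+h^*+\frac\pi2$ has derivative $2e^h$. It is therefore a circle of radius $\frac12$, traversed once counterclockwise.

After translations, the maps $G_n|_{\partial\DD}$ converge uniformly, since their speeds are bounded in $L^2$. Let $G$ be the harmonic extension of the limit. We have
$$\|\Delta G_n\|_{L^1(\DD)}=2\int_{S_n}|H_{S_n}|\longrightarrow0,$$
so $G_n\to G$ in $W^{1,1}_{\mathrm{loc}}(\DD)$. Likewise $u_n\to h$ in $L^1_{\mathrm{loc}}(\DD)$. Hence $G$ is a conformal minimal immersion with the flat metric $e^{2h}|dz|^2$. It is thus planar and congruent to $W$. Let $a$ be its unit normal.

The curves $\gamma_n$, parametrized by arc length, converge uniformly to the boundary circle of $G$, whose unit tangent is $e^{\sigma a}be^{-\sigma a}$ for some unit vector $b\perp a$. The unit tangents converge weakly to a unit vector field, hence strongly in $L^2$.

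Finally, the normal $N\circ G_n$ converges to $a$ almost everywhere, and its Dirichlet energy $\int_{S_n}|A_{S_n}|^2$ tends to $0$. So its trace converges to $a$ in $L^2(d\alpha)$. As $e^{h_n}$ is bounded in $L^2(d\alpha)$, the convergence also holds in $L^1(d\sigma)$.\fin

\subsection{Rigidity of properly embedded surfaces}

\begin{prop}\label{extend}
Let $F:M\to\R^3$ be an isometric immersion with mean curvature $\pm1$ which is not congruent to the inclusion. Then the line bundle $L$ of Lemma \ref{lawson} extends to a flat real line bundle on $\Ob$.
\end{prop}
\pf By the Mayer--Vietoris sequence of $\R^3$, the map $H_1(M;\Z)\to H_1(\Ob;\Z)$ is onto. So it suffices to prove that $\varepsilon$ is trivial on its kernel. Suppose that it is not. Let $S_n$ be given by Proposition \ref{stable}, and let $\ell_n$ be the length of $\partial S_n$. By Lemma \ref{lawson}, $\ell_n\geq\pi/s\geq\pi$.

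The Gauss--Bonnet formula reads
$$\int_{\partial S_n}k=2\pi\chi(S_n)-\int_{S_n}H_{S_n}^2+\frac12\int_{S_n}|A_{S_n}^0|^2 .$$
Hence \eqref{stab} with $f=1$ gives
$$2\ell_n+\frac12\int_{S_n}|A^0_{S_n}|^2\leq2\pi\chi(S_n)+8\beta_n .$$
For large $n$, the surface $S_n$ must be a disc. Letting $n\to\infty$, we get
$$s=1,\qquad\ell_n\to\pi,\qquad\int_{S_n}|A_{S_n}|^2\to0,\qquad\int_{\partial S_n}(k-2)\to0 .$$
Let $\|\xi\|_\infty+\|\nabla\xi\|_2\leq1$ and $|t|\leq\frac12$. Taking $f=\sqrt{1+t\xi}$ in \eqref{stab}, we find
$$0\leq\frac{t^2}2+t\int_{\partial S_n}(k-2)\,\xi+o(1),$$
where $o(1)$ is independent of $\xi$ and $t$. Using both signs of $t$, with $|t|$ tending slowly to $0$, we obtain \eqref{almost}. Thus Proposition \ref{round} applies.

Since $s=1$, we have $Y=-\nu q$, that is, $q=\nu Y$. Along $\gamma_n=\partial S_n$, the vector $\nu$ is the inner conormal of $S_n$, so $\gamma_n'\nu=N$. Equations \eqref{dY} and \eqref{defq} become
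$$\frac{dY}{d\sigma}=NY,\qquad \frac{d}{d\sigma}(F\circ\gamma_n)=-\overline Y\,\gamma_n'\,Y .$$
By Proposition \ref{round} and the first equation, along a subsequence $Y(\gamma_n(\sigma))$ converges uniformly to $e^{\sigma a}Y_0$ for some unit quaternion $Y_0$. The second equation then gives
$$\int_0^{\ell_n}\frac d{d\sigma}(F\circ\gamma_n)\,d\sigma\longrightarrow-\pi\,\overline Y_0\,b\,Y_0\neq0 .$$
But each of these integrals vanishes, because $F\circ\gamma_n$ is a closed curve. This is a contradiction.\fin

We can now state the main result of the paper.

\begin{thm}\label{main}
Let $M\subset\R^3$ be a connected properly embedded surface of constant mean curvature $H\neq0$. Then $M$ is rigid: every isometric immersion $F:M\to\R^3$ with constant mean curvature $\pm H$ is the restriction of an isometry of $\R^3$.
\end{thm}
\pf By scaling and by the choice of the normal, we may assume that $H=1$. Suppose that $F$ is not congruent to the inclusion. Lemma \ref{lawson} provides an $L$-valued spinor $q$ which has a bounded primitive and is not locally constant. By Proposition \ref{extend}, $L$ extends to $\Ob$. This contradicts Theorem \ref{liouville}.\fin

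\subsection{Application: extension of intrinsic isometries}

\begin{cor}
Every intrinsic isometry of a connected properly embedded surface of nonzero constant mean curvature extends to an isometry of $\R^3$.
\end{cor}
\pf Apply Theorem \ref{main} to the composition of the isometry with the inclusion.\fin

\begin{rem}
The limiting case cannot be avoided. On the cylinder of radius $\frac12$, the rotation field $q$ of the associate $\theta=\pi$ is defined up to sign, and changes sign along the circles of length $\pi$. This associate fails to be single valued only because of its translational period.
\end{rem}

\begin{rem}
A complete connected embedded surface of nonzero constant mean curvature and bounded curvature is proper \cite{MT2}. Theorem \ref{main} therefore covers all these surfaces, whatever their genus and area growth, and in particular the triply periodic ones. Two parts of the conjecture of \cite{MT} are not addressed here. One concerns minimal surfaces, for which the associates give no bounded primitive and $d$ need not be bounded. The other concerns complete embedded surfaces which are not proper, if there are any.
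\end{rem}

\end{document}
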